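\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,cite}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\congest}{\ensuremath{\mathsf{CONGEST}}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\tOm}{\tilde{\Omega}}
\newcommand{\tTh}{\tilde{\Theta}}
\newcommand{\cc}{\operatorname{cc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\route}{\operatorname{route}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
\title{The Round Complexity of Distributed Edge Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how the time needed to find a minimum cut in the \congest\ model depends on the number of nodes $n$, the diameter $D$ and the edge connectivity $\lambda$. Our main result is a randomized algorithm that finds an exact minimum cut in $\tO(\lambda D)$ rounds, in any graph with positive, polynomially bounded integer weights. The best previous bounds were $\tO(D+\sqrt n)$, by Dory et al.\ [STOC~'21], and $(\lambda D)^{O(\lambda)}$, by Parter [DISC~'19]. Daga et al.\ [STOC~'19] had asked whether $\mathrm{poly}(\lambda,D,\log n)$ rounds suffice. The algorithm rests on a \emph{resetting technique}, which keeps the clusters of a spanning forest computation shallow by repeatedly replacing them with pieces of a BFS tree.

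For simple unweighted graphs we add an algorithm with round complexity $\tO(D+\sqrt{n/\lambda})$. Together, the two algorithms meet the lower bounds of Ghaffari and Kuhn [DISC~'13], which we extend to the full range of $\lambda$ and all $D=\Omega(\log n)$. In this range the complexity of minimum cut is $\tTh(\min\{\lambda D,\,D+\sqrt n\})$ for weighted graphs and $\tTh(\min\{\lambda D,\,D+\sqrt{n/\lambda}\})$ for simple graphs. In terms of $n$ and $D$ alone, the complexity for simple graphs is $\tTh(D+(nD)^{1/3})$.
\end{abstract}

\section{Introduction}

The edge connectivity $\lambda$ of a network is the least total capacity of a set of links whose failure disconnects it, and a minimum cut is a set of links that attains this value. We ask how quickly a network with $n$ nodes and diameter $D$ can find such a cut when each link carries $O(\log n)$ bits per round, that is, in the \congest\ model~\cite{Peleg}.

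Ghaffari and Kuhn~\cite{GK} showed that a $(2+\epsilon)$-approximation takes $\tO(D+\sqrt n)$ rounds, and Dory, Efron, Mukhopadhyay and Nanongkai~\cite{DEMN} later obtained an exact minimum cut in the same time. This matches the $\tOm(D+\sqrt n)$ lower bound of Das Sarma et al.~\cite{DasSarma}. The hard instances are special, however: they use heavy edges, and their minimum cuts consist of about $\sqrt n$ edges. For simple unweighted graphs, the known lower bound~\cite{GK} is $\tOm(\sqrt{n/\lambda})$, on networks of diameter about $\frac1\lambda\sqrt{n/\lambda}$. None of these lower bounds exceeds $\lambda D$.

The known algorithms for small cuts are far slower than $\lambda D$. Pritchard and Thurimella~\cite{PT} need only $O(D)$ rounds when $\lambda\le2$, but for larger values the best bound independent of $\sqrt n$ is Parter's $(\lambda D)^{O(\lambda)}$~\cite{Parter}. Daga, Henzinger, Nanongkai and Saranurak~\cite{DHNS} asked whether edge connectivity at most $k$ can be tested in $\mathrm{poly}(k,D,\log n)$ rounds. Parter's algorithm settles this for constant $k$ only.

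\para{Our Contribution:} We close these gaps up to polylogarithmic factors.

Our main algorithm, given in Section~\ref{sec:main}, finds an exact minimum cut with high probability in
\[
\tO(\lambda D)
\]
rounds, without knowing $\lambda$. It applies to multigraphs and to graphs with positive integer weights. This answers the question of Daga et al., and it gives an $\tO(D)$-round algorithm whenever $\lambda$ is polylogarithmic. More generally, for any given $k$, the algorithm needs $\tO(kD)$ rounds if some minimum cut has at most $k$ edges, however heavy these edges are.

The usual source of the $\sqrt n$ term is the computation of spanning trees. The lower bound for that task holds even when $\lambda$ is small, so we must avoid it. In Section~\ref{sec:reset} we show that a relaxed task is much easier. In $\tO(D/p)$ rounds we find a \emph{part} of a minimum spanning tree that becomes connected once we add a random $p$-fraction of the edges of a BFS tree. For $p\approx1/\lambda$ these extra edges are likely to miss a fixed minimum cut, so the relaxed task suffices for tree packing. What remains is to search among the two-edge cuts of a subgraph that may have a huge diameter. We solve this with the same technique.

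In Section~\ref{sec:simple} we show that simple graphs of minimum degree $\delta\ge\lambda$ admit an exact algorithm with round complexity $\tO(D+\sqrt{n/\delta})$. This part is a short combination of known tools. In Section~\ref{sec:lower} we adapt the constructions of~\cite{GK} to all values of the parameters. For $D=\Omega(\log n)$, the complexity of exact minimum cut is therefore
\[
\tTh\big(\min\{\lambda D,\;D+\sqrt n\}\big)\ \text{ in weighted graphs,}\qquad
\tTh\big(\min\{\lambda D,\;D+\sqrt{n/\lambda}\}\big)\ \text{ in simple graphs.}
\]
The worst case of the second bound over $\lambda$ is $\tTh(D+(nD)^{1/3})$. For example, simple graphs of polylogarithmic diameter need $\tTh(n^{1/3})$ rounds, where the previous upper bound was $\tO(\sqrt n)$. For $\alpha$-approximation in simple graphs with known $\lambda$, we get the tight bound $\tTh(\min\{\lambda D,\,D+\sqrt{n/(\alpha\lambda)}\})$.

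Our algorithms are randomized, and we have not optimized the logarithmic factors. The upper bounds hold for every $D$, but we do not claim that they are tight for $D=o(\log n)$.

\subsection{Related Work}

After~\cite{GK}, Nanongkai and Su~\cite{NS} improved the approximation factor to $1+\epsilon$. Daga et al.~\cite{DHNS} and Ghaffari, Nowicki and Thorup~\cite{GNT} gave sublinear exact algorithms for simple graphs, before the result of Dory et al.~\cite{DEMN}. Ghaffari and Zuzic~\cite{GZ} solved the exact problem in time proportional to the cost of low-congestion shortcuts~\cite{GH}, which is $\tO(D)$ in networks excluding a fixed minor. Their algorithm is optimal for each network, given the shortcuts, when the weights are chosen adversarially. This does not conflict with our bounds, because those weights create minimum cuts with many edges. Chuzhoy, Parter and Tan~\cite{CPT} approximate $\lambda$ within a logarithmic factor in $\tO((\lambda\log^2n)^{D(D+1)/2})$ rounds, using packings of low-diameter trees.

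We borrow several ideas. The reduction to cuts that cross a spanning tree at most twice is Karger's~\cite{Karger00}, and the packing is by multiplicative weights~\cite{PST}. Growing fragments up to a size limit comes from distributed MST algorithms~\cite{GKP,KP}. Resetting is inspired by Matula's repeated contraction of well-connected edges~\cite{Matula}, which was brought to \congest\ in~\cite{GK}. Its analysis combines the sampling lemma of Karger, Klein and Tarjan~\cite{KKT} with the greedy spanner~\cite{ADDJS}. We recognize two-edge cuts by the random circulations of Pritchard and Thurimella~\cite{PT}, and we recover cuts from linear sketches as in~\cite{AGM,IEWM}. Alternating between short cycles and the removal of degree-two nodes is a classical device; see, e.g.,~\cite{CGPSSW}.

\section{Preliminaries}

\para{Notations and Definitions:} The network is a connected graph $G=(V,E,w)$ with $n\ge2$ nodes, hop diameter $D$, and integer weights between $1$ and $n^{O(1)}$. A multigraph is represented by taking multiplicities as weights. A \emph{simple} graph has all weights equal to $1$.

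For $S\subseteq V$, let $\partial S$ be the set of edges with exactly one end in $S$. If $\emptyset\ne S\ne V$, then $\partial S$ is a \emph{cut}, and its \emph{size} is $w(\partial S)$. The least size of a cut is $\lambda$, and a cut of size at most $\alpha\lambda$ is \emph{$\alpha$-minimum}. We identify an edge set $J$ with the graph $(V,J)$ and write $\cc(J)$ for its number of components. The cuts of $J$ are the sets $J\cap\partial S$. Symmetric difference is denoted by $\oplus$. For $x:E\to\mathbb F_2^r$, define $\dv x(v)=\sum_{e\ni v}x(e)$. Then
\begin{equation}\label{eq:div}
\sum_{v\in S}\dv x(v)=\sum_{e\in\partial S}x(e)\qquad\text{for every }S\subseteq V.
\end{equation}

\para{Communication Model and Problem Statements:} In each synchronous round, every edge carries one \emph{word} of $O(\log n)$ bits in each direction, regardless of its weight. Nodes have distinct identifiers and initially know only their incident edges. Data of an edge is stored at both of its ends. The \emph{name} of an edge consists of its two identifiers and its weight. To output a cut $\partial S$, each node must learn whether it lies in $S$.

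The notation $\tO,\tOm,\tTh$ hides factors polylogarithmic in $n$. \emph{With high probability} (w.h.p.) means with probability at least $1-n^{-c}$, for a constant $c$ that we may choose as large as we like. We omit the negligible contribution of such failures when we compute expectations. Subroutines are stopped when their time bound expires.

Throughout, $T$ is a fixed BFS tree of $G$. It takes $O(D)$ rounds to build $T$ and to tell all nodes $n$ and a $2$-approximation of $D$. \emph{Every subtree of $T$ has diameter at most $2D$.}

A \emph{clustering of diameter $h\geq1$} is a spanning forest of $G$ whose trees have diameter at most $h$. The node sets of the trees are the \emph{clusters}. By pipelining, all clusters can in parallel choose a root, aggregate a vector of $W$ words and broadcast it in $O(h+W)$ rounds. For a clustering $\cC$, we write $|\cC|$ for the number of clusters. The multigraph $J/\cC$ has the clusters as nodes, and its edges are the edges of $J$ that join different clusters.

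\subsection{Black-Box Algorithms}

We use the following known results.

\begin{lemma}[Miller, Peng and Xu~\cite{MPX}]\label{lem:mpx}
Let $\Gamma$ be a multigraph with at most $n$ nodes and let $\beta\in(0,1/2]$ with $1/\beta=O(\log n)$. A breadth-first search with random start times yields a rooted spanning forest of $\Gamma$ of depth $O(\beta^{-1}\log n)$, such that each edge of $\Gamma$ joins different trees with probability at most $\beta$.
\end{lemma}

In each step of this search, a node announces $O(\log n)$ bits and uses only the minimum of what its neighbors announce. Hence, if $\Gamma=J/\cC$ and $\cC$ has diameter $h$, the forest is found in $O(h\beta^{-1}\log n)$ rounds.

\begin{lemma}[Karger~\cite{Karger99}]\label{lem:karger}
There is a constant $c_0$ with the following property. Replace each edge $e$ by $w(e)$ parallel copies, and keep each copy independently with probability $q\ge\min\{1,c_0\log n/\lambda\}$. Then w.h.p.\ every cut $\partial S$ retains between $0.95\,q\,w(\partial S)$ and $1.05\,q\,w(\partial S)$ copies.
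\end{lemma}

\begin{lemma}[Nash-Williams~\cite{NW}, Tutte~\cite{Tutte}]\label{lem:nw}
In a multigraph with edge connectivity $\lambda_H\ge1$ and nonnegative edge lengths, a minimum spanning tree has at most a $2/\lambda_H$ fraction of the total length.
\end{lemma}

Indeed, after every edge is doubled, their theorem gives $\lambda_H$ edge-disjoint spanning trees. We also use the $\tO(D+\sqrt n)$-round algorithm of Dory et al.~\cite{DEMN}, which finds a minimum cut of a weighted graph w.h.p. Two further tools are stated in Section~\ref{sec:simple}, the only place where they are needed.

\section{Tree Sampling and the Resetting Technique}\label{sec:reset}

Bor\r{u}vka's algorithm is slow in \congest\ because its clusters can become very deep. We stop growing the clusters while they are still shallow and join them along randomly sampled edges of $T$. After that, most edges of $T$ lie inside clusters. We then \emph{reset}: we discard the clusters and continue with the subtrees of $T$ that they contain. These subtrees have diameter at most $2D$, so depth does not accumulate from one level to the next.

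\begin{theorem}\label{thm:reset}
Let $J\subseteq E$ be ordered by distinct keys of $O(\log n)$ bits, and let $p\in(0,1]$. In $O(p^{-1}D\log^5n)$ rounds one can compute edge sets $F,P$ and a clustering $\cC$ of diameter $\tO(D/p)$ with the following properties.
\begin{enumerate}
\item[(a)] $F$ is a subset of the minimum spanning forest of $J$.
\item[(b)] Each edge of $G$ belongs to $P$ with probability at most $p$.
\item[(c)] Each cluster lies within one component of $F\cup P$, and w.h.p.\ $|\cC|\le\frac{65}{64}\cc(J)$.
\item[(d)] Suppose that $|\cC|=1$. Then for any $b:V\to\mathbb F_2^r$ with $\sum_vb(v)=0$, a deterministic procedure computes in $\tO(D/p+r)$ further rounds a function $x=\route(b)$ on the edges that vanishes outside $F\cup P$ and satisfies $\dv x=b$.
\end{enumerate}
\end{theorem}

If $J$ is connected, then by (c) w.h.p.\ $|\cC|=1$ and $F\cup P$ is connected. Part (d) holds even though $F\cup P$ may have diameter $\Omega(n)$. We need two lemmas. The first is a standard form of Bor\r{u}vka's algorithm with a size limit.

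\begin{lemma}\label{lem:grow}
Let $\mathcal B$ be a clustering of diameter $h$, let $J$ be an ordered edge set, and let $s\ge1$. In $O(sh\log^2n)$ rounds one can add edges of the minimum spanning forest of $J$ to $\mathcal B$ so that the result is a clustering of diameter $O(sh\log n)$. W.h.p., each new cluster contains at least $s$ clusters of $\mathcal B$ or has no outgoing edge in $J$. In particular, there are at most $|\mathcal B|/s+\cc(J)$ new clusters.
\end{lemma}

\begin{proof}
Call a current cluster \emph{active} if it contains fewer than $s$ clusters of $\mathcal B$ and has an outgoing edge in $J$. In each of $O(\log n)$ steps, every active cluster tosses a coin. On tails it selects its outgoing $J$-edge of least key. This edge is added unless it leads to another active cluster that tossed tails.

The least $J$-edge leaving \emph{any} node set belongs to the minimum spanning forest of $J$, so all added edges do. The merges are star-shaped, and the leaves of the stars have diameter $O(sh)$. Thus each step increases the diameter by $O(sh)$. An active cluster becomes a leaf with probability at least $1/4$, and a merged cluster is active only if its center was. So the expected number of active clusters shrinks by a factor $3/4$ per step, and w.h.p.\ none remains. Finally, a cluster with no outgoing $J$-edge is a union of components of $J$.
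\end{proof}

\begin{lemma}\label{lem:far}
Sample each edge of a multigraph with $N\le n$ nodes independently with probability $p_0$. Call an edge \emph{far} if its ends are at distance more than $d=2\lceil\log_2n\rceil$ in the sampled graph. The expected number of far edges is at most $2N/p_0$.
\end{lemma}

\begin{proof}
Reveal the edges one at a time while building a set $Q$, which is initially empty. An edge is \emph{pending} if, at its turn, its ends are at distance more than $d$ in $Q$. A pending edge is added to $Q$ if it is sampled. Every far edge is pending, and the expected number of pending edges is $\E|Q|/p_0$.

The graph $Q$ has no cycle of length at most $d$. Hence it has no subgraph of minimum degree $3$, as a ball of radius $d/2$ in that subgraph would contain at least $3\cdot2^{d/2}-2>n$ nodes. Deleting nodes of degree at most $2$ one by one shows that $|Q|\le2N$.
\end{proof}

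\begin{proof}[Proof of Theorem~\ref{thm:reset}]
Let $L=\Theta(\log n)$, $p_0=p/L$ and $s=\lceil800/p_0\rceil$. The algorithm has $L$ levels. Level $i$ starts with a set $Z_i\subseteq T$, where $Z_1=\emptyset$. We call the components of $Z_i$ \emph{blocks}. They form a clustering of diameter $2D$. The level has three steps.
\begin{enumerate}
\item \emph{Grow.} Apply Lemma~\ref{lem:grow} to the blocks, with $J$ and $s$. Put the added edges into $F$. Call the resulting clusters \emph{fragments}.
\item \emph{Sample.} Let $P_i$ contain each edge of $T$ independently with probability $p_0$, and put $P_i$ into $P$. Apply Lemma~\ref{lem:mpx} with $\beta=1/(4d)$ to the multigraph that $P_i$ forms on the fragments. Join the fragments along the resulting forest, and call the new clusters \emph{groups}.
\item \emph{Reset.} Let $Z_{i+1}$ consist of all edges of $T$ whose ends lie in the same group. Note that $Z_{i+1}\supseteq Z_i$.
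\end{enumerate}
The output $\cC$ is the set of fragments of level $L$. Fragments have diameter $O(sD\log n)$ and groups have diameter $O(sD\log^3n)$. A level takes $O(sD\log^3n)$ rounds, which gives the stated time.

Parts (a) and (b) are immediate. Fragments consist of blocks joined by edges of $F$, groups consist of fragments joined by edges of $P$, and each block of the next level is a subset of a group. By induction, all these sets lie within components of $F\cup P$.

Let $N_i$ and $N_i'$ be the numbers of blocks and fragments of level $i$, and condition on everything before step~2 of that level. At most $N_i-1$ edges of $T$ join different fragments. By Lemma~\ref{lem:far}, applied to these edges, at most $2N_i'/p_0$ of them are far in expectation. The ends of any other one are joined by a path of at most $d$ sampled edges, so they fall into different groups with probability at most $d\beta=1/4$. Since $N_{i+1}=1+|T\setminus Z_{i+1}|$,
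\[
\E[N_{i+1}]\le1+\frac{N_i-1}{4}+\frac{2N_i'}{p_0}\le\frac{N_i}{4}+\frac{3N_i'}{p_0}.
\]
Lemma~\ref{lem:grow} gives $N_i'\le N_i/s+\cc(J)$. As long as $N_i>s\cdot\cc(J)/64$, we therefore have $N_i'<65N_i/s$ and $\E[N_{i+1}]\le N_i/2$. The sequence $N_i$ never increases, so w.h.p.\ $N_L\le s\cdot\cc(J)/64$. Then $N_L'\le\frac{65}{64}\cc(J)$, which proves (c).

For (d), recall that a demand $b$ with zero sum on a rooted tree is routed on that tree by giving each edge the sum of $b$ over the subtree below it. First route $b$ on the tree of the single cluster of $\cC$. This gives $x$ with $\dv x=b$, supported on $Z_L\cup F$. Now let $i=L-1,\dots,1$, and suppose that $x$ is supported on $Z_{i+1}\cup F\cup P$. Let $b'$ be the divergence of the restriction of $x$ to $Z_{i+1}$. No edge of $Z_{i+1}$ leaves a group of level $i$, so by~\eqref{eq:div} the sum of $b'$ over each group is zero. Set $x$ to zero on $Z_{i+1}$, and then add to $x$ the routing of $b'$ on the trees of the groups. This preserves $\dv x$, and the support of $x$ now lies in $Z_i\cup F\cup P$. At the end it lies in $F\cup P$. Each level costs one pipelined convergecast in the groups.
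\end{proof}

\section{Exact Min-Cut by Resetting}\label{sec:main}

This section proves our main result.

\begin{theorem}\label{thm:main}
There is a distributed algorithm that, given an integer $k\ge1$, outputs a cut and its size in $\tO(kD)$ rounds. If some minimum cut of $G$ has at most $k$ edges, then w.h.p.\ the output is a minimum cut.
\end{theorem}

\begin{corollary}\label{cor:weighted}
W.h.p., a minimum cut of a weighted graph can be found in $\tO(\min\{\lambda D,\,D+\sqrt n\})$ rounds, without prior knowledge of $\lambda$.
\end{corollary}

\subsection{Algorithm Outline}

We may assume that $k\le n^2$. Fix a minimum cut $\partial S^*$ with at most $k$ edges. Until Subsection~\ref{sec:together}, assume that the nodes know a number $\hat\lambda$ with $\lambda\le\hat\lambda<2\lambda$. Let $j=\lceil c_1k\log n\rceil$ for a large constant $c_1$.

One \emph{trial} has three stages and succeeds with constant probability. First we find a connected subgraph $K$ that contains at most two edges of $\partial S^*$. Next we give the edges of $K$ short labels and sketches. From those of two edges, one can tell whether they form a cut of $K$ and, if so, list the corresponding cut of $G$. Finally we contract $K$ in $O(\log n)$ phases, so that the two edges of $\partial S^*$ are brought together before either is lost.

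\subsection{Packing Forests}

\begin{lemma}\label{lem:pack}
In $\tO(kD)$ rounds one can compute a set $K\subseteq E$ that, with at least constant probability, has all of the following properties.
\begin{enumerate}
\item[(K1)] $K$ is connected, and demands in $\mathbb F_2^r$ can be routed on $K$, as in Theorem~\ref{thm:reset}(d), in $\tO(kD+r)$ rounds.
\item[(K2)] $|K\cap\partial S^*|\le2$, and both $S^*$ and $V\setminus S^*$ induce connected subgraphs of $K$.
\item[(K3)] Every cut of $G$ that has at most two edges in $K$ has at most $j$ edges in total.
\end{enumerate}
\end{lemma}

\begin{proof}
Sample a multigraph $H$ as in Lemma~\ref{lem:karger}, with $q=\min\{1,2c_0\log n/\hat\lambda\}$. W.h.p., its edge connectivity satisfies $1\le\lambda_H=O(\log n)$, and $\partial S^*$ has at most $\frac{21}{19}\lambda_H$ copies in $H$. Each copy in $H$ has a \emph{load}, initially $0$, and a \emph{length} $1.1^{\mathrm{load}}$.

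Let $J$ be the set of edges that have a copy in $H$. We perform $\tau=c_2\log^2n$ iterations, for a large constant $c_2$. In iteration $t$, the key of an edge is the least load of its copies, with ties broken by name. We apply Theorem~\ref{thm:reset} to $J$ with $p=1/(20k)$ and obtain sets $F_t$ and $P_t$. Then, for each edge of $F_t$, we increase the load of a least loaded copy by one.

These copies form a subset of a minimum spanning tree of $H$. By Lemma~\ref{lem:nw}, an iteration therefore multiplies the total length by at most $1+0.2/\lambda_H$. So the final load of each copy is at most
\[
\frac{\ln|E(H)|+0.2\,\tau/\lambda_H}{\ln1.1}\le\frac{2.2\,\tau}{\lambda_H},
\]
where we used $\ln|E(H)|=O(\log n)$ and $\lambda_H=O(\log n)$. It follows that $\sum_t|F_t\cap\partial S^*|\le2.5\,\tau$. Hence $|F_t\cap\partial S^*|\le2$ for at least $\tau/6$ values of $t$.

Choose $t$ uniformly at random and let $K_0=F_t\cup P_t$. The set $P_t$ meets $\partial S^*$ with probability at most $1/20$. So with probability at least $1/10$, the set $K_0$ satisfies (K1) and $|K_0\cap\partial S^*|\le2$. Condition on such a set $K_0$. Let $R$ contain each edge $e\in E$ independently with probability $1-\exp(-w(e)/\hat\lambda-1/k)$, and put $K=K_0\cup R$.

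The set $R$ misses $\partial S^*$ with probability at least $e^{-2}$. The graph $K_0\setminus\partial S^*$ has two or three components. If it has two, they are the sides of the cut, and (K2) holds whenever $R$ misses $\partial S^*$. If it has three, then one side is the union of two components $A$ and $A'$. The edges between $A$ and $A'$ have total weight
\[
\tfrac12\big(w(\partial A)+w(\partial A')-\lambda\big)\ge\lambda/2.
\]
So $R$ contains one of them with probability at least $1-e^{-1/4}$, independently of $R\cap\partial S^*$. In both cases (K2) holds with constant probability.

Since $K_0$ is connected, a cut of $G$ is determined by its intersection with $K_0$. Thus at most $n^4$ cuts have at most two edges in $K_0$. Each edge lies in $R$ with probability at least $1/(2k)$. By a Chernoff bound and a union bound, w.h.p.\ each of these cuts that has more than $j$ edges has at least three edges in $R$. This gives (K3).
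\end{proof}

In the next two subsections we assume that (K1)--(K3) hold.

\subsection{Testing Cuts}

\begin{lemma}\label{lem:labels}
In $\tO(kD)$ rounds, each edge $e\in K$ can compute a \emph{label} $z(e)$ of $O(1)$ words and a \emph{sketch} $\phi(e)$ of $O(j)$ words, such that w.h.p.\ the following holds for all $A\subseteq K$ with $1\le|A|\le2$. The set $A$ is a cut of $K$ if and only if $\sum_{e\in A}z(e)=0$. In that case $\sum_{e\in A}\phi(e)$ determines the names of all edges of the unique cut of $G$ that meets $K$ in $A$.
\end{lemma}

\begin{proof}
Choose $y(e)\in\mathbb F_2^r$ uniformly and independently for $e\in K$, where $r=\Theta(\log n)$, and let $y$ be zero outside $K$. Put $z=y+\route(\dv y)$. Then $\dv z=0$, so by~\eqref{eq:div} the labels of any cut of $K$ sum to zero. If $A$ is not a cut of $K$, some cycle of $K$ contains an odd number of edges of $A$. Adding a vector $a$ to $y$ on all edges of this cycle leaves $\dv y$ unchanged, and so it adds $a$ to $\sum_{e\in A}z(e)$. This sum is therefore uniform, and it is zero with probability $2^{-r}$. Take a union bound over all $A$.

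For the sketches, encode the name of each edge $g\in E$ as a nonzero element $a_g$ of a field of size $2^{O(\log n)}$ and characteristic two. Let $\sigma(g)=(a_g,a_g^2,\dots,a_g^{2j})$. Any $2j$ of these vectors are linearly independent, by the Vandermonde determinant. So a set of at most $j$ edges is determined by the sum of its vectors. Put $\phi=\route(\dv\sigma)$. If $A=K\cap\partial S$, then~\eqref{eq:div} gives $\sum_{e\in A}\phi(e)=\sum_{g\in\partial S}\sigma(g)$, and $|\partial S|\le j$ by (K3).
\end{proof}

Assume from now on that the conclusion of the lemma holds. Each bridge of $K$ then recognizes itself and knows its cut of $G$. The other edges of $K$ fall into classes of equal label, which we call \emph{necklaces}. Consider a necklace with at least two edges, and call the components of $K$ minus the necklace its \emph{beads}. Contracting the beads leaves a connected bridgeless graph in which every two edges form a cut. Such a graph is a cycle.

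For distinct edges $e,f$ of a necklace, let $\Delta(e,f)$ be the cut of $G$ that meets $K$ in $\{e,f\}$. Let $\Delta(e,e)=\emptyset$. Then $|\Delta(e,f)|\le j$, the set $\Delta(e,f)$ can be decoded from the two sketches, and $\Delta(e,f)\oplus\Delta(f,g)=\Delta(e,g)$.

A necklace can be too long to collect at one node, so we summarize its parts. An \emph{arc} is a sequence $I=(f_0,\dots,f_m)$, $m\ge0$, of edges of a necklace, together with a directed path along the cycle that starts with $f_0$, ends with $f_m$, repeats no edge, and meets the $f_i$ in this order. The path may also contain other edges of the necklace. Two arcs are \emph{disjoint} if their paths share no edge.

Let $U_i$ be the union of the beads that the path visits between $f_0$ and $f_i$, and call $U=U_m$ the \emph{interior} of $I$. Then $\Delta(f_0,f_i)=\partial U_i$. We split this set into
\[
\pi_i=\partial U_i\cap\partial U
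\qquad\text{and the \emph{inner part}}\qquad
\partial U_i\setminus\partial U .
\]
The edges of the inner part have both ends in $U$. Let $\mu_i$ be their total weight. The set $\pi_i$ consists of the edges between $U_i$ and $V\setminus U$, so $\emptyset=\pi_0\subseteq\pi_1\subseteq\dots\subseteq\pi_m=\partial U$.

The \emph{record} of $I$ contains the label of the necklace and the sketches of $f_0$ and $f_m$. In addition, for each distinct set $\pi$ in the above chain, it contains $\pi$, the least value $\mu_i$ with $\pi_i=\pi$, and the name of an edge $f_i$ that attains it. We store the chain by its successive differences. Since $|\partial U|\le j$, a record takes $O(j)$ words.

\begin{lemma}\label{lem:records}
The record of an arc determines a record of the reversed arc. From the records of two disjoint arcs $I,I'$ of one necklace, one can compute
\begin{enumerate}
\item[(a)] the minimum of $w(\Delta(f,f'))$ over $f\in I$ and $f'\in I'$, and a pair that attains it;
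\item[(b)] a record of the concatenation $II'$, if $I$ and $I'$ have the same direction.
\end{enumerate}
\end{lemma}

\begin{proof}
Reversal replaces $U_i$ by $U\setminus U_i$. This replaces $\pi_i$ by $\partial U\setminus\pi_i$ and leaves $\mu_i$ unchanged.

Use primes for the data of $I'$, and decode $X=\Delta(f_0,f_0')$. The interiors $U$ and $U'$ are disjoint, and each lies on one side of $X$. Hence none of $X$, $\pi_i$, $\pi'_{i'}$ has an edge with both ends in $U$ or both ends in $U'$. From $\Delta(f_i,f'_{i'})=\partial U_i\oplus X\oplus\partial U'_{i'}$ we get
\[
w\big(\Delta(f_i,f'_{i'})\big)=\mu_i+\mu'_{i'}+w(\pi_i\oplus X\oplus\pi'_{i'}).
\]
The minimum is thus attained by entries of the two records, which proves (a).

For (b), decode $Y=\Delta(f_0,f'_{m'})$. This is the boundary of the interior of $II'$, and that interior contains $U\cup U'$. The set $\Delta(f_0,f_i)$ is the disjoint union of its inner part in $I$ and $\Pi=\pi_i$. The set $\Delta(f_0,f'_{i'})$ is the disjoint union of the inner part of $f'_{i'}$ in $I'$ and $\Pi=X\oplus\pi'_{i'}$. In both cases an old pair $(\pi,\mu)$ turns into the new pair $(\Pi\cap Y,\ \mu+w(\Pi\setminus Y))$. Within each arc, $\Pi$ depends only on $\pi$. So the entries that the old records omit are not needed for the new one.
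\end{proof}

\subsection{Searching the Cut Pairs}

A node \emph{reports} a bridge or a pair of edges by remembering it together with the size of its cut in $G$.

\begin{lemma}\label{lem:search}
There is an $\tO(kD)$-round procedure in which all reported sizes are correct and, with probability at least $1/2$, a cut of size $\lambda$ is reported.
\end{lemma}

\begin{proof}
First every bridge of $K$ is reported. This suffices if $|K\cap\partial S^*|=1$. Otherwise $K\cap\partial S^*=\{e^*,f^*\}$. By (K2) neither edge is a bridge, so the two lie on the same necklace.

We maintain a growing set $J\subseteq E$ of \emph{dead} edges, initially the bridges of $K$. The edges of $K\setminus J$ are \emph{live}. Each live edge \emph{owns} an arc that contains it. It stores the record of this arc and the direction in which the arc traverses it. Initially $e$ owns the arc $(e)$. To \emph{compare} two live edges of equal label means to apply Lemma~\ref{lem:records}(a) to their records and report the result. We run $\Lambda=\Theta(\log n)$ phases of the following form.
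\begin{enumerate}
\item \emph{Clusters.} Apply Theorem~\ref{thm:reset} to $J$, ordered by name, with $p=1/(4j\Lambda)$. This gives $P$ and $\cC$. Add $P$ to $J$, and kill every live edge that has both ends in one cluster. Let $\Gamma=(K\cup J)/\cC$.
\item \emph{Short cycles.} Apply Lemma~\ref{lem:mpx} to $\Gamma$ with $\beta=1/12$. Each non-forest edge of $\Gamma$ with both ends in one tree closes a cycle with that tree. On each such cycle, compare every two live edges of equal label. Then kill all edges of these cycles.
\item \emph{Series pairs.} Each live edge picks one of its two clusters uniformly at random. Suppose that a cluster $C$ has exactly two incident edges $\rho,\rho'$ in $\Gamma$, that both are live, and that both picked $C$. Then compare $\rho$ and $\rho'$. Direct the arc of $\rho$ so that it enters $C$ along $\rho$, and the arc of $\rho'$ so that it leaves $C$ along $\rho'$. Give their concatenation to $\rho$, and kill $\rho'$.
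\end{enumerate}

The clusters have diameter $h=\tO(jD)=\tO(kD)$. In step~2 the trees have depth $O(\log n)$. Going down the trees, every cluster learns the edges on its path to the root and the records of the live ones. These are $O(j\log n)$ words. The two ends of each non-forest edge exchange their lists, after which they know the whole cycle and can make the comparisons locally. To kill the cycles, we pass up each tree the least depth of the top of a cycle closed from below. A tree edge dies if this value is smaller than the depth of its lower end. In step~3 a cluster moves $O(1)$ records. Thus a phase takes $\tO(h+j)=\tO(kD)$ rounds. Correctness follows from three claims.

\begin{claim}\label{cl:disjoint}
Step~3 is well defined, and the arcs owned by the live edges of a necklace are always pairwise disjoint.
\end{claim}

In step~3 we have $K\cap\partial C=\{\rho,\rho'\}$. So $\rho$ and $\rho'$ lie on one necklace, and $C$ is the union of the beads on one of the two stretches of the cycle between them. The two arcs, directed as prescribed, have the same direction, and their concatenation fills the gap between them on this stretch. No third arc lies in the gap, since its owner would be a live edge inside $C$, which step~1 excludes. Each live edge takes part in at most one concatenation, so simultaneous concatenations fill different gaps. This proves the claim. In particular, Lemma~\ref{lem:records} applies to every comparison, and all reported sizes are correct.

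\begin{claim}\label{cl:invariant}
With probability at least $3/4$, the following holds after every step. Either a cut of size $\lambda$ has been reported, or $e^*$ and $f^*$ belong to the arcs of two different live edges $\rho_1,\rho_2$ with $J\cap\Delta(\rho_1,\rho_2)=\emptyset$.
\end{claim}

The second alternative holds initially. Suppose that it holds at the start of a phase. Note that comparing $\rho_1$ with $\rho_2$ reports a cut of size $\lambda$. Note also that $\Delta(\rho_1,\rho_2)$ contains no edge of $K$ other than $\rho_1$ and $\rho_2$, so killing other edges of $K$ does no harm.

In step~1, the set $P$ meets $\Delta(\rho_1,\rho_2)$ with probability at most $jp=1/(4\Lambda)$. These events, one per phase, are the only way in which the claim can fail. If $P$ misses the cut, then by Theorem~\ref{thm:reset}(c) each cluster lies on one side of it. Hence $\rho_1$ and $\rho_2$ survive step~1 and form a cut of $\Gamma$. In step~2, a cycle that contains one of them therefore contains both. So they are either compared or both survive.

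In step~3, either $\rho_1$ and $\rho_2$ are compared with each other, or $e^*$ and $f^*$ end up in the arcs of different live edges $\rho_1',\rho_2'$. In the latter case
\[
\Delta(\rho_1',\rho_2')=\Delta(\rho_1,\rho_2)\oplus\Delta(\rho_1,\rho_1')\oplus\Delta(\rho_2,\rho_2').
\]
Each of the last two terms is empty or equals $\partial C$ for a cluster $C$ that had no outgoing dead edge. So no edge that was dead before the step lies in $\Delta(\rho_1',\rho_2')$. The edges killed in the step belong to $K\setminus\{\rho_1',\rho_2'\}$. This proves the claim.

\begin{claim}\label{cl:progress}
W.h.p., $J$ is connected after $\Lambda$ phases.
\end{claim}

Consider a phase, and let $N=|\cC|$. After step~1, each cluster lies within a component of $J$. If $N=1$, then $J$ is connected. Assume $N\ge2$. Let $\Gamma'$ consist of the edges of $\Gamma$ with both ends in the same tree of step~2. Let $\mathcal A$ be the set of clusters that lie on a cycle of $\Gamma'$ or have degree at most $2$ in $\Gamma'$.

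Contracting the $2$-edge-connected components of $\Gamma'$ gives a forest. Every cluster outside $\mathcal A$ is a node of degree at least $3$ in this forest, and every leaf of the forest contains a member of $\mathcal A$. A forest has at least as many leaves as nodes of degree at least $3$, so $|\mathcal A|\ge N/2$. Let $\mathcal A'$ be the set of clusters that have degree at least $3$ in $\Gamma$ but at most $2$ in $\Gamma'$. Fixing three edges at each such cluster shows that $\E|\mathcal A'|\le3\beta N=N/4$.

Call a cluster \emph{touched} if it is incident to a dead edge of $\Gamma$ at the end of the phase. Each cluster in $\mathcal A\setminus\mathcal A'$ is touched with probability at least $1/4$ over the choices of step~3, as there are three cases:
\begin{itemize}
\item It lies on a cycle of $\Gamma'$. Then it lies on one of the cycles killed in step~2.
\item It has degree $1$ in $\Gamma$. Then its edge is a bridge of $K$, and so it is dead.
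\item It has degree $2$ in $\Gamma$. Then either one of its edges is dead after step~2, or both edges pick it with probability $1/4$.
\end{itemize}
So at least $N/16$ clusters are touched in expectation. At the end of the phase, $\cc(J)$ is at most $N$ minus half the number of touched clusters. Its expectation is thus at most $\frac{31}{32}N$. By Theorem~\ref{thm:reset}(c), $N$ is at most $\frac{65}{64}$ times the value of $\cc(J)$ at the start of the phase. Hence each phase multiplies the expectation of $\cc(J)-1$ by at most $\frac{31}{32}\cdot\frac{65}{64}<1$, and the claim follows.

A connected set $J$ meets every cut. So by Claims~\ref{cl:invariant} and~\ref{cl:progress}, a cut of size $\lambda$ is reported with probability at least $1/2$.
\end{proof}

\subsection{Putting the Pieces Together}\label{sec:together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A trial runs the procedures of Lemmas~\ref{lem:pack}, \ref{lem:labels} and~\ref{lem:search}, and selects the smallest report by a convergecast on $T$. The one or two selected edges broadcast their sketches, and all nodes decode a set of at most $j$ edges. Let $S$ consist of the nodes whose path to the root of $T$ contains an odd number of these edges. If the decoded set is a cut, it equals $\partial S$. The nodes compute $w(\partial S)$ by a further convergecast. The trial is discarded if it produces no decodable report or if $S$ is empty.

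Thus a trial takes $\tO(kD)$ rounds, and whatever it returns is a cut with its true size. If $\lambda\le\hat\lambda<2\lambda$, it returns a minimum cut with constant probability. We run $O(\log n)$ independent trials for each of the $O(\log n)$ powers of two $\hat\lambda$ up to $2w(E)$. We output the smallest cut found, or an arbitrary cut if all trials are discarded.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:weighted}]
Run Theorem~\ref{thm:main} for $k=1,2,4,\dots$ until the output has size at most $k$. At that point $\lambda\le k$, so every minimum cut has at most $k$ edges, and the output is a minimum cut w.h.p. Conversely, w.h.p.\ the process stops at the first $k\ge\lambda$. It thus takes $\tO(\lambda D)$ rounds. Interleave it with the algorithm of~\cite{DEMN}, and use the answer that arrives first.
\end{proof}

\section{Exact Min-Cut in Simple Graphs via Star Contraction}\label{sec:simple}

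For large $\lambda$ we use the fact that a simple graph of high minimum degree can be shrunk without losing its minimum cut. This idea was used in \congest\ in~\cite{DHNS,GNT}. The following form is convenient because the contracted sets are stars.

\begin{lemma}[Apers et al.~\cite{AEGLMN}]\label{lem:star}
Let $G$ be a simple graph with minimum degree $\delta>\max\{\lambda,1200\ln n\}$. Make each node a center with probability $1200\ln n/\delta$. Let every other node contract its edge to a uniformly random neighboring center, if it has one. The resulting multigraph has at most $2400\,n\ln n/\delta$ nodes with probability at least $1-n^{-4}$, and it has edge connectivity $\lambda$ with probability at least $2\cdot3^{-13}$.
\end{lemma}

We also use the \emph{Minor-Aggregation} model. In one round of this model, a chosen set of edges is contracted. Each resulting supernode aggregates values held by its nodes. Each edge then learns the results at its two ends and chooses values for them, and each supernode aggregates the values chosen by its edges. All values have $\tO(1)$ bits. Ghaffari and Zuzic~\cite{GZ} find a minimum cut of a weighted graph w.h.p.\ in polylogarithmically many such rounds.

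\begin{theorem}\label{thm:simple}
In a simple graph with minimum degree $\delta$, a minimum cut can be found w.h.p.\ in $\tO(D+\sqrt{n/\delta})$ rounds.
\end{theorem}

\begin{proof}
Compute $\delta$. If $\delta\le1200\ln n$, use~\cite{DEMN}. Otherwise contract stars as in Lemma~\ref{lem:star}, and abandon the attempt unless the number $N$ of stars is between $2$ and $2400\,n\ln n/\delta$. We simulate the algorithm of~\cite{GZ} on the contracted graph.\footnote{Parallel edges can be avoided by subdividing every edge and giving one half weight $n^2$. The new node is simulated by an end of the edge, and the edge counts as contracted when both halves are.}

Let $J$ be the set of edges contracted in one round of that algorithm. Apply Lemma~\ref{lem:grow} to the stars, with $J$ and $s=\lceil\sqrt N\rceil$. This gives clusters of diameter $\tO(\sqrt N)$, each contained in a supernode. A cluster with no outgoing $J$-edge is a whole supernode and aggregates on its own tree. There are at most $\sqrt N$ other clusters. As in~\cite{KP,Thurimella}, the root of $T$ groups them into supernodes by $O(\log n)$ Bor\r{u}vka steps. Each step pipelines one outgoing edge per cluster up $T$ and the new component names down $T$. The aggregates of these clusters are combined and returned in the same way. So one round is simulated in $\tO(D+\sqrt N)$ rounds.

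Repeat the attempt $O(\log n)$ times, and compute the true size of each cut found. Output the smallest of these cuts and the cut around a node of degree $\delta$. The latter is a minimum cut if $\lambda=\delta$. If $\lambda<\delta$, each attempt finds a minimum cut with constant probability.
\end{proof}

\begin{corollary}\label{cor:simple}
In a simple graph, w.h.p.\ a minimum cut can be found in
\[
\tO\big(\min\{\lambda D,\;D+\sqrt{n/\lambda}\}\big)\le\tO\big(D+(nD)^{1/3}\big)
\]
rounds. If $\lambda$ and $\alpha\ge1$ are given, an $\alpha$-minimum cut can be found w.h.p.\ in $\tO(\min\{\lambda D,\,D+\sqrt{n/(\alpha\lambda)}\})$ rounds.
\end{corollary}

\begin{proof}
Interleave Corollary~\ref{cor:weighted} and Theorem~\ref{thm:simple}, and use $\delta\ge\lambda$. The inequality holds because $\min\{a,b\}\le a^{1/3}b^{2/3}$. For the last statement, output a node of minimum degree if $\delta\le\alpha\lambda$. Otherwise run the exact algorithm, whose time is then bounded as claimed.
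\end{proof}

\section{Lower Bounds}\label{sec:lower}

Ghaffari and Kuhn~\cite[Theorems 6.3 and 6.4]{GK}, building on~\cite{DasSarma}, prove lower bounds at the parameter values where $\lambda D$ and the square-root term meet. Their construction, with different dimensions, covers the remaining values. We give the details to show that our upper bounds are tight throughout.

\subsection{Simulation Lemma}

We use the following version of the simulation theorems of~\cite{DasSarma,GK}. Divide the nodes into columns $0,\dots,\ell$, where $\ell\ge2$. Call an edge \emph{long} if the columns of its ends differ by at least $2$.

\begin{lemma}\label{lem:sim}
Suppose that each long edge carries one word per round and that, for each $i$, at most $\gamma$ long edges join columns at most $i$ to columns greater than $i$. Suppose that Alice knows the initial states of all nodes outside column $\ell$, and Bob those of all nodes outside column $0$. With public coins and $O(t\gamma\log n)$ bits of communication, they can simulate $t\le\ell/2$ rounds of any algorithm so that Alice learns the outputs in column $0$.
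\end{lemma}

\begin{proof}
After round $r$, Alice knows the states in the columns up to $\ell-1-r$, and Bob knows those in the columns from $r+1$ on. To advance from $r<t$ to $r+1$, Alice lacks only the messages sent from columns at least $\ell-r$ to columns at most $\ell-2-r$. These use at most $\gamma$ edges, all of them long. Bob can supply them because $\ell-r\ge r+1$. The other direction is symmetric.
\end{proof}

\subsection{Lower Bound for Minimum Cut: Weighted and Simple Graphs}

\begin{theorem}\label{thm:lower}
There is a constant $c$ such that the following holds for all $D\ge c\log n$, $\lambda\ge1$ and $\alpha\ge1$. Consider an algorithm that knows these parameters and, with probability at least $2/3$, finds an $\alpha$-minimum cut in every $n$-node graph of the stated kind with diameter at most $D$ and edge connectivity $\lambda$.
\begin{enumerate}
\item[(a)] For weighted graphs, if $cD\le n$ and $\alpha\lambda\le n^{O(1)}$, it needs $\tOm(\min\{\lambda D,\,D+\sqrt n\})$ rounds. This holds even if an edge of weight $w$ carries $w$ words per round.
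\item[(b)] For simple graphs, if $c\alpha\lambda D\le n$, it needs $\tOm(\min\{\lambda D,\,D+\sqrt{n/(\alpha\lambda)}\})$ rounds.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $q=\lfloor\alpha\lambda\rfloor+2$. We build graphs from \emph{cells}, which are joined by \emph{strong} and \emph{weak} links.
\begin{itemize}
\item In case (a), a cell is one node, a strong link is an edge of weight $q$, and a weak link is an edge of weight $1$. Parallel edges are merged by adding their weights.
\item In case (b), a cell is a clique on $q$ numbered nodes. A strong link joins node $u$ of one cell to node $u+1$ (mod $q$) of the other, for every $u$. A weak link with index $u\le\lambda$ is the edge between the two nodes numbered $u$.
\end{itemize}
A cut of size at most $\alpha\lambda$ neither splits a cell nor separates two strongly linked cells. We may use up to $\nu$ cells, where $\nu=n$ in case (a) and $\nu=n/q$ in case (b). In both cases $\nu\ge cD/3$. Leftover nodes are added to one cell, by edges of weight $q$ in case (a) and by enlarging the clique in case (b). Since
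\[
\min\{\lambda D,\,D+\sqrt\nu\}\le D+\min\{\lambda D,\sqrt\nu\},
\]
it suffices to prove a lower bound for each of the two terms on the right.

For the term $D$, let $r=\lfloor D/5\rfloor$ and take cells $0,\dots,4r$ in a row. Join consecutive cells by strong links, except for one pair, which gets $\lambda$ weak links. This pair is either $(r,r+1)$ or $(3r,3r+1)$. Both graphs have diameter at most $D$ and a unique $\alpha$-minimum cut, of size $\lambda$. This cut separates cell $0$ from cell $2r$ in the first graph but not in the second. Within $r-2$ rounds, the outputs of these two cells have the same joint distribution in both graphs. Hence $\Omega(D)$ rounds are needed.

For the second term, let $\ell=\lfloor\min\{\lambda D/8,\sqrt\nu/2\}\rfloor$. We may assume that $\ell\ge\log^2n$, as otherwise the first bound suffices. Take cells $(a,i)$ for $0\le a,i\le\ell$, where $a$ is the row and $i$ is the column, and link them as follows.
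\begin{itemize}
\item Consecutive cells of each row are strongly linked.
\item Whenever $g\ge1$, $2^g$ divides $i$ and $i+2^g\le\ell$, cells $(0,i)$ and $(0,i+2^g)$ get a weak link with index $1$.
\item For each $a\ge1$ and each $u=1,\dots,\lambda$, the cells of rows $a$ and $0$ in column $\lfloor u\ell/\lambda\rfloor$ get a weak link with index $u$.
\item Alice and Bob hold sets $X,Y\subseteq\{1,\dots,\ell\}$ with $|X\cap Y|\le1$. For each $a\in\{1,\dots,\ell\}\setminus X$, cell $(a,0)$ is strongly linked to $(0,0)$. For each $a\in\{1,\dots,\ell\}\setminus Y$, cell $(a,\ell)$ is strongly linked to $(0,\ell)$.
\end{itemize}
Every node is within $D/8+O(1)$ hops of row $0$, and row $0$ has diameter $O(\log n)$. So the diameter is at most $D$. The only long edges are those of the second kind. They have weight $1$, and Lemma~\ref{lem:sim} applies with $\gamma=O(\log n)$.

If $X\cap Y=\{a\}$, the only cut of size at most $\alpha\lambda$ separates row $a$ from the rest, and its size is $\lambda$. Suppose that the algorithm takes $t\le\ell/2$ rounds. Alice and Bob simulate it, Alice reads a candidate for $a$ from the outputs in column $0$, and they check with $O(\log n)$ more bits whether it lies in $X\cap Y$. This decides whether $X$ and $Y$ are disjoint, with error at most $1/3$ and with $O((t+1)\log^2n)$ bits. That task needs $\Omega(\ell)$ bits, even under the promise $|X\cap Y|\le1$~\cite{KS,Razborov}. Hence $t=\tOm(\ell)$.
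\end{proof}

\para{Remark:} A simple graph with edge connectivity $\lambda$ has diameter $O(n/\lambda)$. So for $\alpha=1$, the upper limits on $D$ in Theorem~\ref{thm:lower} are within a constant factor of the largest possible diameter. Taking $\alpha=1$ and $\lambda=\lceil(n/D^2)^{1/3}\rceil$ in part (b) gives $\tOm(D+(nD)^{1/3})$. Thus all bounds in Corollaries~\ref{cor:weighted} and~\ref{cor:simple} are optimal, up to polylogarithmic factors, in the range of the theorem.

\end{document}
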